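# The Complete Integrability of Poisson Homogeneous Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poisson homogeneous spaces correspond to Lagrangian subalgebras of the Drinfeld double, and Dirac homogeneous spaces to coisotropic ones. We use these two kinds of subalgebras to prove a Poisson Lie counterpart of the Mishchenko–Fomenko conjecture. Let $H$ be a complex algebraic Poisson group whose double satisfies a rationality condition, and let $H/K$ be a Poisson homogeneous space whose Lagrangian subalgebra is algebraic. Then $H/K$, each of its symplectic leaves, and each of its irreducible Poisson subvarieties carries a complete family of commuting rational functions. The group $H$ need not be reductive or solvable. Neither of the two hypotheses can be dropped.

# Chapter 1. Introduction

## 1.1 Complete Integrability

By Liouville's theorem, a Hamiltonian system with $n$ degrees of freedom can be solved by quadratures once $n$ independent commuting integrals are known. On a Poisson variety $M$ of generic rank $2n$, at most $\dim M-n$ independent functions can commute. We call an irreducible complex Poisson variety *completely integrable* if this bound is attained by rational functions. This is a global condition, and it can fail on a four-dimensional torus (Example 7.6). It is unrelated to integrability by a symplectic groupoid, which is established for Poisson homogeneous spaces in [BIL].

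## 1.2 Theorems of Mishchenko–Fomenko and Sadetov

Mishchenko and Fomenko [MF] constructed complete commuting families of polynomials on the dual of a reductive Lie algebra, and conjectured that such families exist for every Lie algebra. Sadetov [Sa] proved the conjecture. Vinberg and Yakimova [VY] extended his theorem to all irreducible Poisson subvarieties of the dual.

## 1.3 Poisson Lie Groups, Homogeneous Spaces

The dual of a Lie algebra is the simplest Poisson Lie group. A general one is described by a Manin triple $(\mathfrak d,\mathfrak g,\mathfrak h)$. Drinfeld [Dr] showed that its Poisson homogeneous spaces $H/K$ correspond to $K$-invariant Lagrangian subalgebras $\mathfrak l\subset\mathfrak d$ with $\mathfrak l\cap\mathfrak h=\mathfrak k$. Robinson [Ro] showed that coisotropic subalgebras classify Dirac homogeneous spaces in the same way.

Poisson Lie theory grew out of the study of integrable systems [STS], so one would like to know whether the spaces in Drinfeld's list are completely integrable. Earlier constructions concern particular structures, mostly the standard one on a semisimple group. They include Coxeter–Toda systems [HKKR], the Kogan–Zelevinsky systems on the double Bruhat cells $G^{u,u}$ and their relatives [KZ, GY, LM], and Reshetikhin's degenerately integrable systems [Re]. We know of no earlier theorem for general Poisson groups.

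## 1.4 Rational Doubles, Results

A *quadratic group* is a connected linear algebraic group $D$ with an invariant metric on its Lie algebra $\mathfrak d$.

**Definition 1.1.** A quadratic group is *rational* if $\mathfrak d=\mathfrak r\oplus\mathfrak d_0$ is the orthogonal sum of the Lie algebras of connected normal subgroups $R$ and $D_0$ such that:

1. $R$ is split reductive, and the metric takes rational values on the cocharacters of a split maximal torus;
2. the Lie algebra $\mathfrak n$ of the unipotent radical $N$ of $D_0$ is coisotropic in $\mathfrak d_0$.

Over $\mathbb C$ the word "split" is automatic. The basic examples are $H\times H$ with $H$ semisimple, and $Q\ltimes\mathfrak q^*$ with $Q$ arbitrary.

In Chapter 3 we show that complete integrability passes in both directions through certain Poisson–Ore extensions. In Chapter 4 we study Poisson brackets on configurations of subalgebras of $\mathfrak d$. In Chapter 5 we attach a Poisson field to a pair of Lagrangian subalgebras, and simplify it by coisotropic reduction until only coadjoint orbits of reductive groups and twisted conjugacy classes remain. In Chapter 6 we treat the latter with a pencil of brackets on products of minimal nilpotent orbits. In Chapter 7 we cut a configuration of four Lagrangian subalgebras along its two diagonals, and obtain the following.

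**Theorem (Complete Integrability of Poisson Homogeneous Spaces).** *Let $D$ be a rational quadratic group over $\mathbb C$, and let $G,H\subset D$ be connected algebraic subgroups such that $(\mathfrak d,\mathfrak g,\mathfrak h)$ is a Manin triple. Let $H/K$ be an algebraic Poisson homogeneous space whose Lagrangian subalgebra is the Lie algebra of an algebraic subgroup. Then every irreducible locally closed Poisson subvariety of $H/K$ is completely integrable. In particular, so are $H/K$ and all of its symplectic leaves.*

The integrals are rational, so for linear Poisson structures the conclusion is weaker than the polynomial statements of [Sa, VY].

Several ideas are borrowed. The brackets on configurations are those of [AKM, LS]. Induction along abelian ideals with a growing ground field is Sadetov's strategy. Limits of commutative subalgebras go back to Vinberg [Vi], and the use of pencils of constant rank to Bolsinov [Bo]. Galleries of flags give Poisson–Ore extensions as in [EL], and our Lax matrix resembles those of [FM].

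# Chapter 2. Preliminaries

## 2.1 Quadratic Groups

The proof passes to function fields, so we work over a finitely generated extension $k$ of $\mathbb C$. Groups, varieties and maps are defined over $k$, and points are geometric points. A homogeneous space need not have a $k$-point. An equivariant family of ideals over a homogeneous space is constant, and hence defined over $k$.

A subalgebra is *algebraic* if it is the Lie algebra of an algebraic subgroup. The corresponding connected subgroup is denoted by the capital letter. Intersections of algebraic subalgebras are algebraic, as are their sums when these are subalgebras. All subalgebras of the Lie algebra of a unipotent group are algebraic. A split solvable group has a chain of connected normal subgroups with quotients $\mathbb G_a$ or $\mathbb G_m$, and its connected subgroups are split.

If $\mathfrak c\subset\mathfrak d$ is a coisotropic subalgebra, then $\mathfrak c^\perp$ is an ideal of $\mathfrak c$. We call $\mathfrak c$ and $C$ *admissible* if $\mathfrak c$ and $\mathfrak c^\perp$ are both algebraic. In that case an algebraic Lagrangian subalgebra $\mathfrak a$ determines another one,
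$$\mathfrak a^{\mathfrak c}=(\mathfrak a\cap\mathfrak c)+\mathfrak c^\perp .$$

## 2.2 Poisson Fields

A *Poisson field* is a finitely generated field $F\supset\mathbb C$ with a Poisson bracket. Subfields contain $\mathbb C$, and transcendence degrees are taken over $\mathbb C$. The bracket defines a skew form on $\Omega_{F/\mathbb C}$. Put
$$n(F)=\operatorname{trdeg}F-\tfrac12\operatorname{rank}F .$$
A Poisson commutative subfield is *complete* if it has transcendence degree $n(F)$. Equivalently, its differentials span a maximal isotropic subspace. The field $F$ is *completely integrable* if it has a complete subfield. It has *algebraic leaves* if the transcendence degree of its field of Casimirs equals its corank.

Both properties pass to finite extensions, and to the fraction field of a tensor product, which we write as $F\otimes F'$. Having algebraic leaves also descends along finite extensions, since the minimal polynomial of a Casimir has Casimir coefficients.

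We use two facts about fields.

**(V)** Suppose a discrete valuation of $F/\mathbb C$ has residue field of transcendence degree $\operatorname{trdeg}F-1$. Then the residue field of a subfield $A$ has transcendence degree $\operatorname{trdeg}A$ if the valuation is trivial on $A$, and $\operatorname{trdeg}A-1$ otherwise.

**(I)** If a rational function in $F(t)$ takes values in a subfield $A$ at infinitely many $t\in\mathbb C$, then it lies in $A(t)$.

## 2.3 Results from Lie Theory

**(F1)** (Rosenlicht.) Let a connected algebraic group act on an irreducible variety. On a dense invariant open set, the orbits are the fibres of a map given by invariant rational functions, whose differentials span the conormal spaces of the orbits.

**(F2)** (Elashvili's conjecture, proved in [Ya, dG, CM].) The centralizer of any element of a reductive Lie algebra has index equal to the rank. Here the index is the least dimension of a coadjoint stabilizer.

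**(F3)** ([PY].) For $\mathfrak q$ reductive and $a$ in a dense open subset of $\mathfrak q^*$, the Mishchenko–Fomenko algebra with shift $a$ is complete on every coadjoint orbit. We may take $a$ to be a $k$-point.

**(F4)** ([Bo], [PY, §1.1].) Suppose the skew forms $\lambda\omega_0+\mu\omega$ have the same rank for all $[\lambda:\mu]\in\mathbb P^1$. Then the kernels of any infinitely many of them span a subspace which is maximal isotropic for each of them.

**(F5)** (Gantmacher; see [OV, Ch. 4, §4].) Let $\mathfrak s$ be semisimple with adjoint group $S$, let $\tau_0$ be a pinned automorphism, and let $T_0$ be the identity component of its fixed points in the maximal torus. Every semisimple element of $S\tau_0$ is $S$-conjugate into $T_0\tau_0$. The fixed algebras of elements of $T_0\tau_0$ are finite in number, and are reductive with Cartan subalgebra $\mathfrak t_0$. The general one is $\mathfrak t_0$.

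**(F6)** ([BT].) A subgroup of a reductive group with nontrivial unipotent radical lies in a canonically associated proper parabolic subgroup.

# Chapter 3. Elementary Extensions

**Definition 3.1.** An extension of Poisson fields $F\subset F'=F(x)$, with $x$ transcendental, is *elementary* if both fields have algebraic leaves and
$$\{f,x\}=\sigma(f)x+\delta(f),\qquad \sigma(f),\delta(f)\in F,$$
for all $f\in F$. We write $\sim$ for the equivalence relation generated by elementary extensions and isomorphisms.

If $F\sim F'$ and $F''$ has algebraic leaves, then $F''\otimes F\sim F''\otimes F'$.

**Theorem 3.2.** *If $F\sim F'$, then $F$ is completely integrable if and only if $F'$ is.*

*Proof.* Let $F\subset F'=F(x)$ be elementary, and put $n=n(F)$. The bracket satisfies $\deg\{f,h\}\le\deg f+\deg h$ for the degree in $x$. Hence, for a commutative subfield $A\subset F'$, the residue field $\bar A\subset F$ at $x=\infty$ is commutative. The rank of $F'$ exceeds that of $F$ by $0$ or $2$.

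*Equal ranks.* Here $n(F')=n+1$, and the corank grows by one. So $F'$ has a Casimir transcendental over $F$. Adjoining it to a complete subfield of $F$ gives a complete subfield of $F'$. Conversely, if $A\subset F'$ is complete, then $\bar A$ is complete by (V).

*Different ranks.* Here $n(F')=n$, so a complete subfield of $F$ is complete in $F'$. Conversely, let $A\subset F'$ be complete. The corank drops, so some Casimir $\varphi$ of $F$ is not a Casimir of $F'$. If the degree vanishes on $A^\times$, then $\bar A$ is complete. Otherwise $\operatorname{trdeg}\bar A=n-1$, and it suffices to show that $\varphi$ is transcendental over $\bar A$, for then $\bar A(\varphi)$ is complete.

1. Suppose $\sigma(\varphi)\neq0$. Choose an element of $A$ with leading term $ax^m$, where $m\ne0$. Taking leading terms of its brackets with elements of degree zero shows that the derivation
$$b\mapsto\{b,a\}+ma\,\sigma(b)$$
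of $F$ vanishes on $\bar A$. It does not vanish on $\varphi$, so $\varphi$ is transcendental over $\bar A$.

2. Suppose $\sigma(\varphi)=0$. Replacing $x$ by $x/\delta(\varphi)$, we have $\{\varphi,\cdot\}=\partial_x$. By the Jacobi identity, translations of $x$ are Poisson automorphisms.

   We first make $A$ translation invariant. Adjoin a Casimir $t$, and let $A_t\subset F'(t)$ be the image of $A(t)$ under $x\mapsto x+t$. Its residue field at $t=\infty$ is a commutative subfield of $F'$, of transcendence degree $n$ by (V). For $c\in\mathbb C$, the substitution $(x,t)\mapsto(x+c,t-c)$ preserves $A_t$ and the valuation. So this residue field is stable under $x\mapsto x+c$, and we take it as our new $A$.

   We may again assume that the degree does not vanish on $A^\times$. Then $\{\varphi,A\}=\partial_xA\ne0$, so $\varphi$ is transcendental over $A$. For $h\in A$ of degree zero, (I) gives $h(x+t)\in A(t)$. Its value at $t=\infty$ is the residue of $h$. Thus $\bar A\subset A$, and $\varphi$ is transcendental over $\bar A$. ∎

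# Chapter 4. Configurations, Cutting

## 4.1 Vertices, The Bracket

Let $D$ be a quadratic group. We write $\mathfrak d_z$ for the stabilizer algebra of a point $z$ in a homogeneous space $Z$, so that $T_z^*Z=\mathfrak d_z^\perp$.

**Definition 4.1.** A *vertex* is a homogeneous space $Z$ with an equivariant family of algebraic Lagrangian subalgebras $\Lambda_z\subset\mathfrak d\oplus\bar{\mathfrak d}$ of one of the following kinds.

1. *Plain:* $\Lambda_z=\{(\eta-\xi,\eta+\xi):\eta\in\mathfrak d_z,\ \xi\in\mathfrak d_z^\perp\}$. A homogeneous space with admissible stabilizer algebras is a plain vertex, which we call *coisotropic*.
2. A *space of pairs:* $\Lambda_z=\mathfrak b_z\oplus\mathfrak a_z$, where $\mathfrak a_z,\mathfrak b_z\subset\mathfrak d$ are algebraic Lagrangian subalgebras and $\mathfrak d_z=\mathfrak a_z\cap\mathfrak b_z$.

In both cases $(\gamma,\gamma')\mapsto\gamma'-\gamma$ maps $\Lambda_z$ onto $\mathfrak d_z^\perp$, with kernel the diagonal copy of $\mathfrak d_z$.

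Let $Z_1,\dots,Z_n$ be cyclically ordered vertices, and let $w=(z_i)\in\prod Z_i$. The conormal space to the $D$-orbit of $w$ is
$$V_w=\Big\{(\xi_i):\ \xi_i\in\mathfrak d_{z_i}^\perp,\ \sum\xi_i=0\Big\}.$$
A *chain* for $\xi\in V_w$ is a cyclic sequence $X_i\in\mathfrak d$ with $X_i-X_{i-1}=\xi_i$. It is unique up to adding a constant. Choose $(\gamma_i,\gamma_i')\in\Lambda_{z_i}$ with $\gamma_i'-\gamma_i=\xi_i$. Define a tangent vector $v(X)=(v_i)$ and a bilinear form on $V_w$ by
$$v_i=X_{i-1}-\gamma_i=X_i-\gamma_i'\pmod{\mathfrak d_{z_i}},\qquad \omega(\xi,\xi')=\sum_i\langle v_i,\xi_i'\rangle. \tag{4.1}$$
The form is skew, because $2\langle v_i,\xi_i\rangle=\langle X_i,X_i\rangle-\langle X_{i-1},X_{i-1}\rangle$. At a plain vertex $v_i=\frac12(X_{i-1}+X_i)$. At a coisotropic vertex $v_i\equiv X_{i-1}\equiv X_i$.

**Definition 4.2.** A *configuration variety* is an irreducible, locally closed, $D$-stable subvariety $W\subset\prod Z_i$ to which all the vectors $v(X)$ are tangent at general points. We put $F(W)=k(W)^D$.

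By (F1), restriction maps $V_w$ onto the span of the differentials of $F(W)$ at a general point. Its kernel lies in the kernel of $\omega$. So $\omega$ defines a $k$-linear bracket on $F(W)$. We record three consequences of (4.1).

*Merging.* Two consecutive vertices with Lagrangian stabilizers are moved by the same $X_i$. Merging a $D$-orbit in their product into one space of pairs therefore changes neither $v$ nor the bracket. If the pair ranges over an irreducible $D$-stable variety $Y'$, we merge it after replacing $k$ by $k(Y')^D$ and $Y'$ by its generic orbit.

*Forgetting.* Suppose we omit a vertex, or replace a plain vertex by a plain quotient. Chains pull back, compatibly with $v$. So a dense open part $W_0$ of the image of $W$ is a configuration variety, and $F(W_0)\subset F(W)$ is a Poisson subfield.

*Neighbours.* The vector $v(X)$ moves consecutive coisotropic vertices by the same element of $\mathfrak d$. At a space of pairs, it moves $\mathfrak a_z$ together with a coisotropic vertex that follows, and $\mathfrak b_z$ together with one that precedes. Thus $v(X)$ satisfies the linearization of any $D$-invariant condition on such neighbours. If such conditions build $W$ one vertex at a time, as a tower of fibre bundles, their linearizations cut out $TW$. In that case $W$ is a configuration variety.

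**Proposition 4.3.** *$F(W)$ is a Poisson field with algebraic leaves.*

*Proof.* A plain vertex is a quasi-Poisson manifold with zero bivector [LS, §3]. Geometrically, a space of pairs covers an orbit in a product of two plain vertices. Up to sign, $\omega$ is the restriction to $V_w$ of the bivector of the fusion product, and the vectors $v(X)$ with $X_0=0$ are its Hamiltonian vectors. The Jacobiator of a fusion product is a trivector tangent to the $D$-orbits [AKM], so it vanishes on $V_w$. Since the $v(X)$ are tangent to $W$, the Jacobi identity holds on $F(W)$.

For the second claim we may pass to a finite extension of $k$ and to a component of $W$. Choose base points $o_i\in Z_i$, and let $\tilde W$ be a component of $\{u\in D^n:(u_io_i)\in W\}$. Define
$$\Phi:\tilde W\to D^n,\qquad \Phi(u)=(u_i^{-1}u_{i+1})_i .$$
Let $\Gamma\subset(D\times D)^n$ be the connected algebraic group with Lie algebra $\bigoplus\Lambda_{o_i}$. It acts on $D^n$ by $d_i\mapsto\lambda_i'd_i\lambda_{i+1}^{-1}$. A variation $\delta u_i=\eta_iu_i$ is sent by $\Phi$ to a vector tangent to the $\Gamma$-orbit exactly when
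$$\eta_{i+1}-\eta_i=\gamma_i'-\gamma_{i+1}\quad\text{for some }(\gamma_i,\gamma_i')\in\Lambda_{z_i}.$$
Putting $X_i=\eta_i+\gamma_i'$, this says that $\eta$ projects to some $v(X)$.

Apply (F1) to the closure of $\Gamma\cdot\Phi(\tilde W)$, and pull the invariants back to $\tilde W$. Their differentials span the annihilator of the lifts of the vectors $v(X)$. These lifts include the tangents to the $D$-orbits and to the fibres of $\tilde W\to W$. So the pulled-back functions are algebraic over $F(W)$, and they are Casimirs. Together with $k$ they have transcendence degree equal to the corank. ∎

## 4.2 Affine Line Bundles

**Lemma 4.4.** *Suppose $W$ is obtained from a configuration variety $W_0$ in one of the following ways.*

1. *A plain vertex $Z_i$ is replaced by a plain vertex which is open in an equivariant affine line bundle over $Z_i$.*
2. *A coisotropic vertex is inserted next to a coisotropic vertex $Z_i$, the pair ranging over a $D$-orbit which is an affine line bundle over $Z_i$.*

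*Then $F(W_0)\subset F(W)$ is an equality or an elementary extension.*

*Proof.* Write $k(W)=k(W_0)(\lambda)$, with $\lambda$ an affine coordinate on the line. Suppose some invariant function depends on $\lambda$. The barycentre of its finite zeros and poles is an invariant section, which we take to be $\lambda=0$.

The scalings of $\lambda$ now commute with $D$, so they preserve $F(W)$. By (I), $h(t\lambda)\in F(W)(t)$ for $h\in F(W)$. When this fraction is reduced and has monic denominator, its coefficients are monomials in $\lambda$ over $k(W_0)$. Hence $F(W)$ is generated by such monomials, and
$$F(W)=F(W_0)(x),\qquad x=c\lambda^m,\quad m>0.$$

For $f\in F(W_0)$, the vector $v(X)$ moves a point of the line bundle by an element of $\mathfrak d$ which depends only on the point of $W_0$. So it maps $\lambda$ to an affine function of $\lambda$. Thus $\{f,x\}$ is a polynomial of degree at most $m$ in $\lambda$. It lies in $F(W_0)(x)$, so it is affine in $x$. Proposition 4.3 finishes the proof. ∎

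## 4.3 Cutting

Let $Z_i$ and $Z_j$, with $i<j$, be coisotropic vertices whose stabilizers at $w$ are $\mathfrak c_i$ and $\mathfrak c_j$. Let $W_1$ be obtained from $W$ by keeping only $Z_i,\dots,Z_j$. Let $W_2$ be obtained by forgetting $Z_{i+1},\dots,Z_{j-1}$. For $\xi\in V_w$ put $s(\xi)=\xi_{i+1}+\dots+\xi_{j-1}$.

**Lemma 4.5 (Cutting).** *Suppose that, at a general point, $s(\xi)\in\mathfrak c_i+\mathfrak c_j$ implies $s(\xi)\in\mathfrak c_i^\perp+\mathfrak c_j^\perp$. If $F(W_1)$ and $F(W_2)$ are completely integrable, then so is $F(W)$.*

The hypothesis is automatic when $\mathfrak c_i$ and $\mathfrak c_j$ are Lagrangian.

*Proof.* Let $V_1,V_2\subset V_w$ consist of the covectors supported on the vertices of $W_1,W_2$. For $\xi\in V_1$, the chain with $X_{i-1}=0$ has $v=0$ at all vertices of $W_2$. So $\omega(V_1,V_2)=0$.

For $\eta\in\mathfrak c_i^\perp\cap\mathfrak c_j^\perp$, let $\hat\eta\in V_1\cap V_2$ have entries $\eta$ at $i$ and $-\eta$ at $j$. Then $\omega(\hat\eta,\xi)=\langle\eta,s(\xi)\rangle$. Hence any $\xi$ orthogonal to $V_1\cap V_2$ has $s(\xi)\in\mathfrak c_i+\mathfrak c_j$. By the hypothesis, it lies in $V_1+V_2$.

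Let $A_\nu\subset F(W_\nu)$ be complete subfields containing $k$. Let $U_\nu\subset V_\nu$ consist of the covectors whose restrictions to $W_\nu$ lie in the span of $dA_\nu$. Then $U_\nu$ is maximal isotropic in $V_\nu$, so it contains $V_1\cap V_2$. If $\xi$ is orthogonal to $U_1+U_2$, we can therefore write $\xi=\xi^1+\xi^2$ with $\xi^\nu\in V_\nu$. Each $\xi^\nu$ is orthogonal to $U_\nu$, and so lies in it. Thus $U_1+U_2$ is maximal isotropic in $V_w$, and $A_1$ and $A_2$ generate a complete subfield. ∎

# Chapter 5. Spaces of Pairs, Reduction

In this chapter $D$ is rational and $Y$ is a space of pairs. We often write $\mathfrak a,\mathfrak b$ for $\mathfrak a_y,\mathfrak b_y$. For an admissible subgroup $C$, put
$$F(Y,C)=F(Y\times D/C)=k(Y)^C.$$
A function $f\in k(Y)^C$ has gradient $\nabla f\in(\mathfrak a+\mathfrak b)\cap\mathfrak c^\perp$, and (4.1) becomes
$$\{f,h\}=-\langle(\nabla f)_{\mathfrak a},\nabla h\rangle, \tag{5.1}$$
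for any decomposition $\nabla f=(\nabla f)_{\mathfrak a}+(\nabla f)_{\mathfrak b}$. Exchanging $\mathfrak a$ and $\mathfrak b$ only changes the sign of the bracket.

Let $B\subset R$ be a Borel subgroup, with Lie algebra $\mathfrak t\oplus\mathfrak u$. Let $\mathfrak n^\circ\subset\mathfrak n$ be the orthogonal of $\mathfrak n$ in $\mathfrak d_0$. It is an isotropic ideal, and hence abelian. The group $BN$ is admissible and split solvable.

## 5.1 Changing the Solvable Subgroup

**Lemma 5.1.** *Admissible split solvable subgroups $C\subset C'$ are joined by a chain of admissible subgroups, each of codimension one in the next.*

*Proof.* Choose $B$ so that $\mathfrak c'\subset\mathfrak t+\mathfrak u+\mathfrak d_0$. Then $\mathfrak u\subset\mathfrak c$, since $\mathfrak c$ is coisotropic. Consider the chain of ideals of $\mathfrak t+\mathfrak u+\mathfrak d_0$ given by
$$\mathfrak u\ \subset\ \mathfrak u+\mathfrak n^\circ\ \subset\ \mathfrak u+\mathfrak n\ \subset\ \cdots\ \subset\ \mathfrak t+\mathfrak u+\mathfrak n\ \subset\ \mathfrak t+\mathfrak u+\mathfrak d_0,$$
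where the dots come from a full flag of subtori. Each member $\mathfrak j$ is algebraic, and so is $\mathfrak j^\perp$ because $D$ is rational. Hence $\mathfrak c+(\mathfrak c'\cap\mathfrak j)$ is admissible, with orthogonal $\mathfrak c'^\perp+(\mathfrak c^\perp\cap\mathfrak j^\perp)$.

We may therefore assume that, for consecutive members $\mathfrak j\subset\mathfrak j'$,
$$\mathfrak c'\cap\mathfrak j\subset\mathfrak c,\qquad \mathfrak c'=\mathfrak c+(\mathfrak c'\cap\mathfrak j').$$
Then $\mathfrak c^\perp/\mathfrak c'^\perp$ is a subquotient of $\mathfrak j^\perp/\mathfrak j'^\perp$. The dotted steps have dimension one, so there is nothing to prove for them.

In the second and the last step, $C^\perp/C'^\perp$ is unipotent. So every connected subgroup between $C$ and $C'$ is admissible. The products of $C$ with the members of a normal series of $C'$ give the required chain.

In the first step, $\mathfrak c'=\mathfrak c+(\mathfrak c'\cap\mathfrak n^\circ)$. A normal series of $C$ gives a chain of algebraic ideals $\mathfrak v$ of $\mathfrak c$ from $\mathfrak c'^\perp$ to $\mathfrak c^\perp$, with steps of dimension one. For each of them $\mathfrak v^\perp=\mathfrak c+(\mathfrak v^\perp\cap\mathfrak n^\circ)$. The second summand is a $\mathfrak c$-stable subspace of the abelian unipotent ideal $\mathfrak n^\circ$. So $\mathfrak v^\perp$ is an algebraic subalgebra, and it is admissible. ∎

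**Proposition 5.2.** *For every admissible split solvable subgroup $C$, we have $F(Y,C)\sim F(Y,BN)$.*

*Proof.* The Borel $k$-subgroups of $R$ are conjugate over $k$, so we may assume $\mathfrak c\subset\mathfrak t+\mathfrak u+\mathfrak d_0$. Let $\mathfrak c_0$ be the projection of $\mathfrak c$ to $\mathfrak d_0$. The subalgebra $\mathfrak t+\mathfrak u+\mathfrak c_0+\mathfrak n$ defines a split solvable group containing $C$ and $BN$. It is admissible, since its orthogonal lies in $\mathfrak u+\mathfrak n^\circ$.

By Lemma 5.1 it remains to compare groups $C\subset C'$ of codimension one. The curve $C'/C$ is $\mathbb A^1$ or $\mathbb A^1\setminus0$, with $C'$ acting by affine maps. So Lemma 4.4(1) applies to $D/C\to D/C'$. ∎

We write $[Y]$ for the common equivalence class of these fields.

## 5.2 Coisotropic Reduction

Let $E\subset D$ be admissible, and let $Y_E\subset Y$ be an $E$-orbit, defined over $k$, along which $\mathfrak a\subset\mathfrak e$. Put
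$$\bar D=E/E^\perp,\qquad\bar Y=Y_E/E^\perp,\qquad\bar{\mathfrak a}=\mathfrak a/\mathfrak e^\perp,\qquad\bar{\mathfrak b}=\mathfrak b^{\mathfrak e}/\mathfrak e^\perp .$$
Since $\mathfrak e^\perp\subset\mathfrak a$, the intersection $\bar{\mathfrak a}\cap\bar{\mathfrak b}$ is the image of $\mathfrak a\cap\mathfrak b$. So $\bar Y$ is a space of pairs for $\bar D$, which we call a *reduction* of $Y$.

If $C\subset E$ is admissible, then $E^\perp\subset C$ and
$$k(Y_E)^C=F(\bar Y,C/E^\perp). \tag{5.2}$$
The bracket of this field is still given by (5.1). Indeed, a gradient along $Y_E$ is defined modulo $\mathfrak e^\perp$ and lies in $\mathfrak c^\perp\subset\mathfrak e$. Its $\mathfrak b$-component therefore lies in $\mathfrak b\cap\mathfrak e$.

**Proposition 5.3.** *Let $\mathfrak i$ be an isotropic ideal which either satisfies $\mathfrak n^\circ\subset\mathfrak i\subset\mathfrak d_0$, or is the Lie algebra of a central torus of $R$. Suppose $\mathfrak i\cap\mathfrak a\neq0$. Then $[Y]=[\bar Y]$ for a reduction over an extension of $k$, with $\bar D$ rational and $\dim\bar D<\dim D$.*

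*Proof.* Both $\mathfrak i$ and $\mathfrak i^\perp$ are algebraic. In the first case this is because $\mathfrak i^\perp\cap\mathfrak d_0\subset\mathfrak n$, and in the second it follows from rationality. So $\mathfrak e_y=\mathfrak a_y+\mathfrak i^\perp$ is admissible, with nonzero orthogonal $\mathfrak a_y\cap\mathfrak i$. The subalgebra $\mathfrak c=(\mathfrak t+\mathfrak u+\mathfrak n)\cap\mathfrak i^\perp$ is admissible and lies in every $\mathfrak e_y$.

The orbits $E_y\cdot y$ are the fibres of an equivariant map $Y\to Z$. Geometrically it is $D/D_y\to D/D_yE_y$, and it descends to $k$ because it is canonical. Its generic fibre is an orbit $Y_E$ over $k'=k(Z)$, and $k(Y)^C=k'(Y_E)^C$. By (5.2) and Proposition 5.2, $[Y]=[\bar Y]$.

In the first case $\mathfrak r$ is unchanged, and the image of $\mathfrak n\cap\mathfrak e$ is a coisotropic unipotent ideal in the other summand. In the second case $\mathfrak d_0$ is unchanged, and $\mathfrak r$ is replaced by $(\mathfrak r\cap\mathfrak i^\perp)/\mathfrak i$. So $\bar D$ is rational. ∎

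**Proposition 5.4.** *Suppose the projection of $\mathfrak a$ to $\mathfrak r$ has nonzero unipotent radical. Then $[Y]=[\bar Y]$ for a reduction with $\bar D$ rational and $\dim\bar D<\dim D$.*

*Proof.* By (F6), $\mathfrak a_y$ determines a proper parabolic subalgebra $\mathfrak p_y\subset\mathfrak r$ containing its projection. Let $P\supset B$ be the standard parabolic of this type. Put $E=PD_0$, $C=BN$ and $Y_E=\{y:\mathfrak p_y=\mathfrak p\}$. The group $\bar D$ is rational, with $\mathfrak r$ replaced by a Levi subalgebra.

Let $s_1\cdots s_l$ be a reduced word for the shortest representative of the open double coset in $P\backslash R/B$. Let $W_j\subset Y\times D/C$ consist of the points whose flag has position $s_1\cdots s_j$ relative to $\mathfrak p_y$. Then $F(W_l)=F(Y,C)$, and $F(W_0)=k(Y_E)^C$.

Each $s_1\cdots s_j$ is the shortest representative of its double coset. So a flag in this position is $s_j$-adjacent to exactly one flag in position $s_1\cdots s_{j-1}$, and every $s_j$-neighbour of the latter has position $s_1\cdots s_j$. Hence inserting an $s_j$-adjacent flag after the flag of $W_{j-1}$ gives a configuration variety which maps isomorphically to $W_j$. By Lemma 4.4(2), $F(W_{j-1})\sim F(W_j)$. Now apply (5.2). ∎

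## 5.3 Reduced Spaces of Pairs

**Definition 5.5.** A space of pairs is *reduced* if $\mathfrak r$ is semisimple, $\mathfrak n$ is Lagrangian in $\mathfrak d_0$, and each of $\mathfrak a,\mathfrak b$ is the sum of a semisimple Lagrangian subalgebra of $\mathfrak r$ and a complement to $\mathfrak n$ in $\mathfrak d_0$.

**Theorem 5.6.** *There is a reduced space of pairs $Y'$, for a rational group $D'$ over an extension of $k$, with*
$$[Y']=[Y],\qquad\dim D'\le\dim D,\qquad\dim(\mathfrak a'\cap\mathfrak b')\le\dim(\mathfrak a\cap\mathfrak b).$$

*Proof.* Apply Propositions 5.3 and 5.4, to $\mathfrak a$ or to $\mathfrak b$, for as long as possible. We show that the result is reduced. By symmetry it suffices to examine $\mathfrak a$.

1. The projections of $\mathfrak a$ to $\mathfrak r$ and $\mathfrak d_0$ are coisotropic, with orthogonals $\mathfrak a_{\mathfrak r}=\mathfrak a\cap\mathfrak r$ and $\mathfrak a_0=\mathfrak a\cap\mathfrak d_0$. The quotients $\operatorname{pr}_{\mathfrak r}(\mathfrak a)/\mathfrak a_{\mathfrak r}$ and $\operatorname{pr}_{\mathfrak d_0}(\mathfrak a)/\mathfrak a_0$ are Lie algebras of isogenous groups. The first group is reductive, since Proposition 5.4 does not apply. In the second quotient, the image of $\mathfrak n\cap\operatorname{pr}_{\mathfrak d_0}(\mathfrak a)$ is a coisotropic unipotent ideal. This ideal must vanish, so both quotients vanish. Thus $\mathfrak a=\mathfrak a_{\mathfrak r}\oplus\mathfrak a_0$, and $A_{\mathfrak r}$ is reductive.

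2. As an $A_{\mathfrak r}$-module, $\mathfrak r\cong\mathfrak a_{\mathfrak r}\oplus\mathfrak a_{\mathfrak r}^*$. So the centre of $\mathfrak a_{\mathfrak r}$ lies in the centre of $\mathfrak r$, and it is Lagrangian there. It is zero, since Proposition 5.3 does not apply. Hence $\mathfrak r$ and $\mathfrak a_{\mathfrak r}$ are semisimple.

3. We now work inside $\mathfrak d_0$. Let $\mathfrak i\supset\mathfrak n^\circ$ be a maximal isotropic ideal over $k$. The quadratic Lie algebra $\mathfrak i^\perp/\mathfrak i$ is nilpotent. It is abelian, since otherwise its centre would meet its derived algebra in a nonzero $D$-stable isotropic subspace. As $\mathfrak a_0\cap\mathfrak i=0$, we have $\mathfrak d_0=\mathfrak a_0+\mathfrak i^\perp$. The Lagrangian subspace $\mathfrak i+(\mathfrak a_0\cap\mathfrak i^\perp)$ is normalized by $\mathfrak a_0$ and by $\mathfrak i^\perp$, so it is an ideal. By maximality it equals $\mathfrak i$. Thus $\mathfrak i$ is Lagrangian and $\mathfrak d_0=\mathfrak a_0\ltimes\mathfrak i$.

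4. Let $\mathfrak v$ be the centre of the unipotent radical of $\mathfrak a_0$. Since $\mathfrak v$ is abelian, $[\mathfrak i,\mathfrak v]\subset\mathfrak i\cap\mathfrak v^\perp$. So $\mathfrak v+(\mathfrak i\cap\mathfrak v^\perp)$ is a Lagrangian ideal. It lies in $\mathfrak n$, and hence contains $\mathfrak n^\circ$. Since Proposition 5.3 does not apply to it, $\mathfrak v=0$. Therefore $A_0$ is reductive and $\mathfrak i=\mathfrak n$. ∎

# Chapter 6. The Semisimple Case

In this chapter $D=R$ is split semisimple and rational, and $Y$ is a space of pairs with $\mathfrak a$ and $\mathfrak b$ semisimple.

## 6.1 Preparations

The first lemma is a special case of known classifications [De].

**Lemma 6.1.** *Over an algebraically closed field we can write $\mathfrak d=\mathfrak s\oplus\bar{\mathfrak s}$ so that $\mathfrak a$ is the diagonal and $\mathfrak b$ is the graph of an automorphism $\tau$.*

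*Proof.* As an $\mathfrak a$-module, $\mathfrak d\cong\mathfrak a\oplus\mathfrak a$. The isotypic component of a simple ideal $\mathfrak a_i$ is the centralizer of the other simple ideals of $\mathfrak a$, so it is a subalgebra. Distinct components commute, because $\mathfrak a_i\otimes\mathfrak a_j$ does not occur in $\mathfrak d$. So each component is an ideal.

A component is not simple, since a Killing form cannot vanish on $\mathfrak a_i$. It is therefore a sum of two simple ideals, and $\mathfrak a_i$ is the graph of an anti-isometry between them. Thus $\mathfrak a$ and $\mathfrak b$ each define a perfect matching of the simple ideals of $\mathfrak d$. The union of two matchings is bipartite, and its two parts give $\mathfrak s$ and $\bar{\mathfrak s}$. ∎

Let $\tau\in S\tau_0$, in the notation of (F5), and put $r=\dim T_0$.

**Lemma 6.2.** *The index of $\mathfrak a\cap\mathfrak b$ is $r$. Moreover, $\dim(\mathfrak b\cap\operatorname{Ad}_u\mathfrak a)=r$ for $u$ outside a subset of codimension at least two in $D$.*

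*Proof.* We have $\mathfrak a\cap\mathfrak b\cong\mathfrak s^\tau$. Write the Jordan decomposition as $\tau=\tau_s\exp(\operatorname{ad}\nu)$. Then $\mathfrak s^\tau$ is the centralizer of $\nu$ in $\mathfrak s^{\tau_s}$, which is reductive of rank $r$. So it has index $r$ by (F2), and its dimension lies in $r+2\mathbb Z_{\ge0}$.

By (F5) and the finiteness of nilpotent orbits, the conjugacy classes in $S\tau_0$ form finitely many families with at most $r$ parameters. Those with fixed algebra of dimension at least $r+2$ therefore fill a set of codimension at least two. Finally, $u\mapsto\operatorname{Ad}_u^{-1}\mathfrak b$ is a submersion from $D$ onto the graphs of elements of $S\tau_0$. ∎

Let $O\subset\mathfrak d$ be the product of the minimal nilpotent orbits of the simple ideals. For $e\in O$ we have $\operatorname{ad}_e^3=0$. Complete the components of $e$ to $\mathfrak{sl}_2$-triples. Let $\mathfrak z$ be the span of their semisimple elements, and let $\mathfrak p_e=\mathfrak m\oplus\mathfrak u_e$ be the associated parabolic subalgebra. Then
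$$\mathfrak d_e=(\mathfrak m\cap\mathfrak z^\perp)\oplus\mathfrak u_e,\qquad \mathfrak d_e^\perp=[e,\mathfrak d]=\mathfrak z\oplus\mathfrak u_e .$$
Let $\rho$ be the automorphism of $\mathfrak m=\mathfrak p_e/\mathfrak u_e$ which is $-1$ on the central subspace $\mathfrak z$ and $+1$ on its orthogonal. The space $\Lambda_e$ of Definition 4.1(1) is
$$\Lambda_e=\{(\gamma,\gamma')\in\mathfrak p_e\oplus\mathfrak p_e:\ \gamma'\equiv\rho(\gamma)\bmod\mathfrak u_e\}.$$
This is an algebraic subalgebra, so $O$ is a plain vertex. The same holds, with a smaller $\mathfrak z$, after projectivizing some factors of $O$. Projectivizing all of them gives a flag variety $D/P$. Two general points of $D/P$ are opposite parabolics.

## 6.2 A Pencil of Brackets

For $e=(e_1,\dots,e_m)\in O^m$, put
$$u(z)=\exp(ze_m)\cdots\exp(ze_1).$$

**Lemma 6.3.** *For large $m$, the maps $e\mapsto\sum e_j\in\mathfrak d$ and $e\mapsto u(1)\in D$ are dominant. For general $e$, no nonzero element of $\mathfrak d$ commutes with all the $e_j$, and $\dim(\mathfrak b\cap\operatorname{Ad}_{u(z)}\mathfrak a)=r$ for every $z\ne0$.*

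*Proof.* The irreducible cone $O$ spans $\mathfrak d$. The closure of $\exp O$ is irreducible, contains the identity and generates $D$. This gives all but the last claim, say for $m\ge m_0$.

For $m\ge2m_0$, the map $e\mapsto u(1)$ is a product of two dominant maps in disjoint variables. It is a submersion wherever one of them is, and hence outside codimension two. So the preimage of the exceptional set of Lemma 6.2 has codimension at least two. Its saturation under the scalings $e\mapsto ze$ is therefore not dense. ∎

**Proposition 6.4.** *For large $m$, the field $F(Y\times O^m)$ is completely integrable.*

*Proof.* At the generic point $(y,e)$, identify
$$V=\Big\{(\xi_1,\dots,\xi_m):\ \xi_j\in[e_j,\mathfrak d],\ \sum\xi_j\in\mathfrak a+\mathfrak b\Big\}.$$
We can choose chains $X_0,\dots,X_m$ with $X_0\in\mathfrak a$ and $X_m\in\mathfrak b$. These are unique up to a constant in $\mathfrak a\cap\mathfrak b$, and they do not move $y$. Write $\xi_j=[e_j,\eta_j]$ and $v_j=\frac12(X_{j-1}+X_j)$. We have two skew forms on $V$,
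$$\omega(\xi,\xi')=\sum\langle v_j,\xi_j'\rangle,\qquad\omega_0(\xi,\xi')=\sum\langle\eta_j,\xi_j'\rangle .$$
The annihilator of $V$ in $\bigoplus\mathfrak d/\mathfrak d_{e_j}$ is the diagonal image of $\mathfrak a\cap\mathfrak b$. We claim that every member of the pencil has corank $r$.

1. *The form $\omega_0-z\omega$, with $z\ne0$.* A covector lies in the kernel if and only if $\eta_j-zv_j\equiv\zeta\bmod\mathfrak d_{e_j}$ for a single $\zeta\in\mathfrak a\cap\mathfrak b$. After adding $\zeta/z$ to the chain, this reads
$$X_j-X_{j-1}=\tfrac z2\,[e_j,X_{j-1}+X_j].$$
Since $\operatorname{ad}_{e_j}^3=0$, it is equivalent to
$$X_j=\exp(z\operatorname{ad}e_j)X_{j-1}. \tag{6.1}$$
Such chains are parametrized by $X_m\in\mathfrak b\cap\operatorname{Ad}_{u(z)}\mathfrak a$. By Lemma 6.3, a nonzero one is not constant, and the corank is exactly $r$.

It now suffices to bound the remaining two coranks by $r$ from above.

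2. *The form $\omega_0$.* Its kernel consists of the covectors $\xi_j=[e_j,\zeta]$ with $\zeta\in\mathfrak a\cap\mathfrak b$ and $[\sum e_j,\zeta]\perp\mathfrak a\cap\mathfrak b$. So $\zeta$ stabilizes the general linear form $\langle\sum e_j,\cdot\rangle$ on $\mathfrak a\cap\mathfrak b$. By Lemma 6.2 the corank is at most $r$.

3. *The form $\omega$.* Its kernel comes from the solutions of
$$X_0\in\mathfrak a,\qquad(X_{j-1},X_j)\in\Lambda_{e_j},\qquad X_m\in\mathfrak b .$$
By semicontinuity, it suffices to find one $e$ for which these form a space of dimension at most $r$.

   Let $\mathfrak q_\pm\subset\mathfrak s$ be the opposite parabolics defined by the highest and lowest roots of the simple ideals. Put $\mathfrak p_\pm=\mathfrak q_\pm\oplus\mathfrak q_\mp$, with common Levi subalgebra $\mathfrak m$ and unipotent radicals $U_\pm$. Choose $x\in D$ so that $\mathfrak b'=\operatorname{Ad}_x^{-1}\mathfrak b$ is the graph of a general element of $T_0\tau_0$. This element preserves $\mathfrak q_\pm$. Hence $\mathfrak a\cap\mathfrak p_\pm$ and $\mathfrak b'\cap\mathfrak p_\pm$ lie in $\mathfrak m$, and $\dim(\mathfrak a\cap\mathfrak b')=r$.

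   The groups $U_\pm$ generate $D$. So for large $m$ we can write $x=g_1\cdots g_m$, with $g_j\in U_{\epsilon_j}$ and alternating signs $\epsilon_j$. Put $x_j=g_1\cdots g_j$, and choose $e_j$ with
$$\mathfrak p_{e_j}=\operatorname{Ad}_{x_j}\mathfrak p_{\epsilon_j}=\operatorname{Ad}_{x_{j-1}}\mathfrak p_{\epsilon_j}.$$
Given a solution, put $\ell_j=\operatorname{Ad}_{x_j}^{-1}X_j$. For $0<j<m$ we have $\ell_j\in\mathfrak p_+\cap\mathfrak p_-=\mathfrak m$. Also $\ell_0\in\mathfrak a\cap\mathfrak m$ and $\ell_m\in\mathfrak b'\cap\mathfrak m$. The equations become $\ell_j=\rho(\ell_{j-1})$. Since $\rho$ preserves $\mathfrak a\cap\mathfrak m$, the solution is determined by $\ell_m\in\mathfrak a\cap\mathfrak b'$. This proves the claim.

It remains to realize the kernels by functions. The orbits $D\mathfrak a$ and $D\mathfrak b$ in the Grassmannian are defined over $k$, and their stabilizer algebras are $\mathfrak a$ and $\mathfrak b$. For a $D$-invariant rational function $f$ on $D\mathfrak a\times D\mathfrak b$ and $z\in\mathbb C^\times$, define
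$$f_z(y,e)=f\big(\operatorname{Ad}_{u(z)}\mathfrak a_y,\ \mathfrak b_y\big)\in F(Y\times O^m).$$
By (F1), the gradients $X_m$ of these $f$ in the first variable span $\mathfrak b\cap\operatorname{Ad}_{u(z)}\mathfrak a$. Define $X_j$ from $X_m$ by (6.1). The variation $\delta e_j=[\eta,e_j]$ changes $f_z$ by
$$\langle X_j,\ \eta-\exp(z\operatorname{ad}e_j)\eta\rangle=\langle X_j-X_{j-1},\eta\rangle .$$
So the differentials $df_z$ span the kernel of $\omega_0-z\omega$. By (F4), the functions $f_z$ generate a complete subfield over $k$. ∎

## 6.3 From Minimal Orbits to Flags

**Proposition 6.5.** *Suppose that $[Y']$ is completely integrable for every space of pairs $Y'$ of a rational group of dimension less than $\dim D$, over every $k$. Then $[Y]$ is completely integrable.*

*Proof.* Projectivize the factors of $O^m$ one at a time. Proposition 6.4, Lemma 4.4(1) and Theorem 3.2 show that $F(Y\times(D/P)^m)$ is completely integrable. We first refine the first parabolic to a Borel subalgebra.

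For a general point $(y,\mathfrak p_1,\dots,\mathfrak p_m)$, define
$$\mathfrak c_0=(\mathfrak a\cap\mathfrak p_1)+\operatorname{rad}\mathfrak p_1,\qquad
\mathfrak c_m=(\mathfrak b\cap\mathfrak p_m)+\operatorname{rad}\mathfrak p_m,$$
$$\mathfrak c_j=(\mathfrak c_{j+1}\cap\mathfrak p_j)+\operatorname{rad}\mathfrak p_j\qquad(1\le j<m),$$
where $\operatorname{rad}$ is the solvable radical. General parabolics of this type are opposite. So, by Lemma 6.1, each $\mathfrak c_j$ is the preimage of a semisimple Lagrangian subalgebra in the semisimple quotient of its parabolic. It is admissible and self-normalizing, and it determines that parabolic. There are finitely many conjugacy classes of such subalgebras, so $\mathfrak c_j$ ranges over a coisotropic vertex.

Let $W$ be the variety of tuples
$$(y,\ \mathfrak c_0,\ \beta,\ \mathfrak c_1,\dots,\mathfrak c_m),$$
where $\beta\in D/B$ is any Borel subalgebra of $\mathfrak p_1$. It is defined by conditions on neighbours, which determine the $\mathfrak c_j$ successively from $y,\beta,\mathfrak p_2,\dots,\mathfrak p_m$. Hence $W$ is a configuration variety, and
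$$F(W)=F\big(Y\times D/B\times(D/P)^{m-1}\big).$$

Cut $W$ at $\mathfrak c_0$ and $\mathfrak c_1$. Write $\mathfrak p_1=\mathfrak m\oplus\mathfrak u_1$. The sum $\mathfrak c_0+\mathfrak c_1$ is the direct sum of $\mathfrak c_0^\perp+\mathfrak c_1^\perp$ and the centre of $\mathfrak m$. Both $\mathfrak c_0^\perp+\mathfrak c_1^\perp$ and $\beta^\perp$ lie in $[\mathfrak m,\mathfrak m]\oplus\mathfrak u_1$. So the hypothesis of Lemma 4.5 holds.

The piece without $\beta$ has field $F(Y\times(D/P)^m)$. The other piece consists of triples $(\mathfrak c_0,\beta,\mathfrak c_1)$ in a common parabolic. Move that parabolic to $\mathfrak p$. All covectors then lie in $[\mathfrak m,\mathfrak m]\oplus\mathfrak u_1$, and $\omega$ depends only on their images in $[\mathfrak m,\mathfrak m]$. After merging, the field of this piece represents $[Y']$ for a space of pairs of the smaller rational group $P/\operatorname{rad}P$. By Lemma 4.5, $F(W)$ is completely integrable.

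Finally, choose a reduced word for the Weyl group element whose Bruhat cell in $D/B$ maps isomorphically to the open cell of $D/P$. Starting from $Y\times D/B$, insert a gallery of flags whose type is this word repeated $m-1$ times. By Lemma 4.4(2), the resulting field is equivalent to $F(Y,B)$. The resulting variety maps birationally, by a forgetful map, to $Y\times D/B\times(D/P)^{m-1}$. So $F(W)\sim F(Y,B)$, and Theorem 3.2 applies. ∎

# Chapter 7. Poisson Homogeneous Spaces

## 7.1 Integrability of Spaces of Pairs

**Theorem 7.1.** *Let $Y$ be a space of pairs for a rational group $D$. Then $[Y]$ is completely integrable. If $\mathfrak a\cap\mathfrak b=0$, then $[Y]$ contains a field with zero bracket.*

*Proof.* We use induction on $\dim D$, for all $k$ at once. By Theorems 5.6 and 3.2 we may assume that $Y$ is reduced. Let $Y_{\mathfrak r}$ be the $R$-orbit formed by the pairs $(\mathfrak a_{\mathfrak r},\mathfrak b_{\mathfrak r})$. By Proposition 6.5, $F(Y_{\mathfrak r},B)$ is completely integrable.

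The algebra $\mathfrak q=\mathfrak d_0/\mathfrak n$ is reductive, and $\mathfrak n=\mathfrak q^*$. Levi subgroups of $D_0$ are conjugate under $N$, so
$$\mathfrak b_0=\exp(\operatorname{ad}\mu)\,\mathfrak a_0$$
for a unique $\mu\in[\mathfrak d_0,\mathfrak n]$. The map $y\mapsto\mu$ is equivariant, with image a coadjoint orbit $\Omega$. We have $\mathfrak a_0\cap\mathfrak b_0\cong\mathfrak q_\mu$, so $Y/N\to Y_{\mathfrak r}\times\Omega$ is finite.

For $x\in\mathfrak a_0\cong\mathfrak q$, the function $\langle x,\mu\rangle$ has gradient
$$[\mu,x]=-x+(x+[\mu,x])\in\mathfrak a_0+\mathfrak b_0 .$$
By (5.1), these functions have the Lie–Poisson bracket up to sign, and they commute with $F(Y_{\mathfrak r},B)$. Thus $F(Y,BN)$ is a finite extension of the product over $k$ of $F(Y_{\mathfrak r},B)$ and $k(\Omega)$. It is completely integrable by (F3).

If $\mathfrak r\ne0$, then $\mathfrak a_{\mathfrak r}\cap\mathfrak b_{\mathfrak r}$ has dimension at least $r>0$. If $\mathfrak q\ne0$, then $\mathfrak q_\mu\ne0$. So a reduced space with $\mathfrak a\cap\mathfrak b=0$ has $\mathfrak d=0$, and its bracket vanishes. ∎

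## 7.2 The Main Theorem

Let $G,H\subset D$ and $H/K$ be as in Section 1.4, with Poisson bivector $\pi$ and algebraic Lagrangian subalgebra $\mathfrak l$. For $x=hK$, identify $T_x^*(H/K)$ with a subspace of $\mathfrak g=\mathfrak h^*$. Up to a sign convention for $\pi$, Drinfeld's correspondence [Dr] states that
$$\mathfrak l_x:=\operatorname{Ad}_h\mathfrak l=\{\eta+\alpha:\ \eta\in\mathfrak h,\ \alpha\in T_x^*(H/K),\ \eta\cdot x=\pi^\sharp\alpha\}. \tag{7.1}$$
Let $L$ be the product of $K$ with the connected group of $\mathfrak l$. Then $H/K\to D/L$ is a finite cover of an $H$-orbit. By (7.1), the symplectic leaves are the connected components of the preimages of $G$-orbits. In particular, they are locally closed subvarieties.

**Theorem 7.2.** *Every irreducible locally closed Poisson subvariety $M\subset H/K$ is completely integrable.*

*Proof.* The subalgebra $\mathfrak c=\mathfrak h^{\mathfrak t+\mathfrak u+\mathfrak n}$ is Lagrangian, algebraic and solvable. Let
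$$W\subset D/H\times D/L\times D/G\times D/C$$
be a dense open part of the $D$-saturation of the image of $\{eH\}\times M\times\{eG\}\times D/C$. We describe $F(W)$ in two ways.

*The diagonal from $D/H$ to $D/G$.* Since $\mathfrak d=\mathfrak h\oplus\mathfrak g$, a covector at $(eH,x,eG,z)$ is determined by arbitrary elements $\xi_2\in\mathfrak l_x$ and $\xi_4\in\mathfrak d_z$. It has a unique chain with $X_0,X_1\in\mathfrak h$ and $X_2,X_3\in\mathfrak g$. For this chain,
$$v_1=v_3=0,\qquad v_2=-(\xi_2)_{\mathfrak h},\qquad v_4=(\xi_4)_{\mathfrak h}.$$
By (7.1), $v_2=-\pi^\sharp(\xi_2)_{\mathfrak g}$, which is tangent to $M$. So $W$ is a configuration variety.

The group $G\cap H$ is finite, so $\mathbb C(M\times D/C)$ is a finite extension of $F(W)$. The formulas above identify it, as a Poisson field, with
$$\mathbb C(M)\otimes F(Y_0,C).$$
Here $\mathbb C(M)$ has the bracket $\pm\pi$, and $Y_0=D$ is the space of pairs $(\operatorname{Ad}_d\mathfrak g,\operatorname{Ad}_d\mathfrak h)$. Forgetting the last vertex and applying Proposition 4.3 shows that $\mathbb C(M)$ has algebraic leaves.

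*The diagonal from $D/L$ to $D/C$.* Both stabilizers are Lagrangian, so Lemma 4.5 applies. Each of the two pieces is the product of $D/C$ with an irreducible $D$-stable variety, lying in $D/H\times D/L$ or in $D/L\times D/G$. After merging, its field has the form $F(Y,C)$, which is completely integrable by Theorem 7.1. Hence so are $F(W)$ and its finite extension $\mathbb C(M)\otimes F(Y_0,C)$.

*Cancellation.* Since $\mathfrak g\cap\mathfrak h=0$, Theorem 7.1 gives $F(Y_0,C)\sim\mathbb C(Z)$ for a variety $Z$ with zero bracket. By Theorem 3.2, $\mathbb C(M\times Z)$ has a complete subfield. We may assume that it contains $\mathbb C(Z)$. Choose a transcendence basis of it over $\mathbb C(Z)$, and restrict this basis to $M\times\{z\}$ for a general $z\in Z$. This gives $n(\mathbb C(M))$ independent commuting rational functions on $M$. ∎

## 7.3 Examples

**Example 7.3. Belavin–Drinfeld Structures.** Let $H$ be simple, embedded diagonally in $D=H\times H$, with the difference of the Killing forms as metric. A Belavin–Drinfeld structure is given by a combinatorial triple and a Cartan parameter $r_0$. If $r_0$ is rational, then $\mathfrak g$ is algebraic. The equations for $r_0$ are linear over $\mathbb Q$, so rational solutions are Zariski dense for every triple. For each such structure, including the standard one, Theorem 7.2 applies to:

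- the group $H$ and its dual group $G$;
- every flag variety $H/P$, with $\mathfrak l=\mathfrak h^{\mathfrak p\oplus\mathfrak p}$;
- every conjugacy class, twisted conjugacy class and symmetric space of $H$, with $\mathfrak l$ the graph of an automorphism.

All symplectic leaves of these spaces are therefore completely integrable, in every Lie type.

**Example 7.4. Cotangent Doubles.** For any connected linear algebraic group $Q$, the group $Q\ltimes\mathfrak q^*$ is rational. Taking $H=\mathfrak q^*$ gives the rational form of the theorems of [Sa, VY] for algebraic Lie algebras.

A decomposition $\mathfrak q=\mathfrak q_1\oplus\mathfrak q_2$ into algebraic subalgebras gives the bicrossproduct Poisson groups, with Lie algebras $\mathfrak q_i\ltimes\operatorname{ann}(\mathfrak q_i)$. An algebraic subalgebra $\mathfrak f$, with $\mu\in\mathfrak q^*$ such that $\mu([\cdot,\cdot])$ is nondegenerate on $\mathfrak f$, gives a triangular structure on $H=Q$, with
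$$\mathfrak g=\exp(\operatorname{ad}\mu)\big(\mathfrak f\ltimes\operatorname{ann}(\mathfrak f)\big).$$
These groups, their duals, and all of their symplectic leaves are completely integrable.

**Example 7.5. Dirac Homogeneous Spaces.** Let $H$ be as in Theorem 7.2, and let $\mathfrak c$ classify a Dirac homogeneous space over $H/K$ as in [Ro]. Then $\mathfrak k+\mathfrak c^\perp$ is a $K$-invariant Lagrangian subalgebra meeting $\mathfrak h$ in $\mathfrak k$. If $\mathfrak c$ is admissible, the Poisson structure it defines on $H/K$ is completely integrable.

**Example 7.6. The Hypotheses Are Needed.** Give $T=(\mathbb C^\times)^4$ the bracket $\{x_i,x_j\}=q_{ij}x_ix_j$, with the $q_{ij}$, $i<j$, algebraically independent over $\mathbb Q$. This is a symplectic homogeneous space for $T$ with its zero Poisson structure.

A complete subfield would have transcendence degree two. The exponents of its lexicographic leading monomials would then form a lattice of rank two. Leading monomials of commuting functions commute, so this lattice would be isotropic for $q$. That would give a nontrivial integer relation among the $q_{ij}$. Hence $T$ is not completely integrable.

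The double can be realized as $T\times\mathfrak t^*$, which is rational, but then $\mathfrak l$ is not algebraic. It can also be realized as $T\times T$, with the factors paired by $q^{-1}$. Then $\mathfrak l$ is the diagonal, which is algebraic, but the metric is not rational.
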